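# Bulk universality and the Kenyon–Okounkov conjecture for tilings of arbitrary simply connected domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider uniformly random domino or lozenge tilings of large simply connected domains, with no regularity assumption on the boundary. We prove that the centered height function converges to independent Dirichlet Gaussian free fields on the components of the liquid region, in the complex structure given by the limit shape. This is the Kenyon–Okounkov conjecture. We also prove the Cohn–Kenyon–Propp conjecture on local statistics, which was open for dominoes. The main tools are a discrete Schwarz–Pick inequality and an energy bound, both valid in every domain.

## 1. Introduction

Okounkov and Reshetikhin [OR] expected the correlations of a random stepped surface to be determined by its limit shape, and verified this for skew plane partitions. In the liquid region this expectation has two standard forms. Local statistics should be given by the Gibbs measure of the local slope [CKP, Conjecture 13.5]. Global fluctuations should be given by a Gaussian free field [KO]. We prove both.

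### 1.1. Results

The black vertices are the points $x\in\mathbb Z^2$, and the white vertices are $x^\circ=x+(\frac12,\frac12)$. Join $x^\circ$ to $x,\ x+e_1,\ x+e_2$ by edges of weight 1, and to $x+e_1+e_2$ by a *special* edge of weight $d\in\{0,1\}$. We always regard this graph as a square lattice, but matchings use only edges of weight 1. Thus $d=1$ gives dominoes and $d=0$ gives lozenges.

A *domain* is a finite vertex set $V$ with a perfect matching, such that no cycle in $V$ surrounds a vertex outside $V$. Every tileable simply connected union of squares or triangles is a domain. Connected components are independent, so we pass to one whenever convenient.

Let $M$ be a uniform perfect matching of $V$. Its height function $H$ is defined on faces and has deterministic boundary values. On crossing an edge with its white end on the left, $H$ increases by $1_{\{\text{edge}\in M\}}-1_{\{\text{edge special}\}}$. For $x\in\mathbb R^2$, $H(x)$ denotes the value at the face $\lfloor x\rfloor+(0,\frac12)$.

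For $z$ in the upper half-plane $\mathbb H$ put
$$\mathbf z=(z_1,z_2)=\Big(z,-\frac{1+z}{1-dz}\Big),\qquad \mathbf z^x=z_1^{x_1}z_2^{x_2},\qquad \mathbf s(z)=\tfrac1\pi(\arg z_1,\arg z_2).$$
The map $\mathbf s$ parametrizes the interior of the set of admissible slopes. Let $\mu_z$ be the ergodic Gibbs measure of slope $\mathbf s(z)$.

**Hypothesis (H).** The $V_n$ are domains and $\Omega$ is a bounded open set. For each compact $\mathcal K\subset\Omega$, all vertices of $n\mathcal K$ eventually lie in $V_n$. Each point of $\partial\Omega$ is a limit of points $v_n/n$ with $v_n$ a vertex outside $V_n$. Finally, $n^{-1}\mathbb EH_n(nx)\to h(x)$ locally uniformly in $\Omega$.

This holds in the setting of the variational principle [CKP]. The *liquid region* $\mathcal L$ is the largest open set on which $h$ is $C^1$ with $\nabla h=\mathbf s(z(x))$ for some $z(x)\in\mathbb H$. Its Kenyon–Okounkov complex structure calls $f$ holomorphic if
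$$\mathcal Df:=(1+z_2)\partial_1f+(1+z_1)\partial_2f=0 .$$

**Theorem A.** Assume (H). Suppose $h$ is differentiable at $x\in\Omega$ with $\nabla h(x)=\mathbf s(z)$, $z\in\mathbb H$, and let $x_n/n\to x$. Then the matching seen from $x_n$ converges locally in law to $\mu_z$.

**Theorem B.** Assume (H). Each component $U$ of $\mathcal L$ has a conformal isomorphism $\phi:U\to\mathbb H$. For $\varphi\in C_c^\infty(\mathcal L)$, the variables $\int(H_n-\mathbb EH_n)(nx)\varphi(x)\,dx$ converge jointly, in law and in moments, to those of the centered Gaussian field with covariance
$$G(x,y)=-\frac1{2\pi^2}\log\left|\frac{\phi(x)-\phi(y)}{\phi(x)-\overline{\phi(y)}}\right|$$
for $x,y$ in the same component, and $0$ for different components.

Proposition 11 also gives the asymptotics of the inverse Kasteleyn matrix. We do not treat fluctuations in multiply connected domains, or non-uniform weights.

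### 1.2. Previous work

For lozenges, the local statistics conjecture was proved by Aggarwal [A]. For dominoes it was known only for special families of domains. The edge predictions of [OR] were proved for broad classes of lozenge domains in [AH, HYZ, AG].

Free field fluctuations were known for specially constructed boundaries [K2, K3, BLR, L] and for integrable families [P, BK, BGG]. The strongest result with frozen boundary is Huang's [H]. It treats lozenge tilings of polygons whose sides cycle through the three directions, assuming a connected liquid region and no forced interior height. Independence of different components is predicted there. The general conjecture is recorded as open in [GZ]. Theorem B is new for both lattices, and our proofs use neither [A] nor [H].

### 1.3. Method

The commutator of the inverse Kasteleyn matrix with a lattice translation is a sum of boundary terms, and these terms all have the same sign (Section 2). It follows that a local transfer matrix takes each generic value a bounded number of times (Section 3). Length–area arguments then control the inverse Kasteleyn matrix without any analysis of the boundary or of the frozen region (Sections 4 and 5). Sections 6–8 deduce the theorems.

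Our coefficient maps are a form of the discrete holomorphic functions on T-graphs and t-embeddings [KS, CLR]. The sign count is in the tradition of Cauchy's rigidity lemma and [GGT]. The compactness scheme is modelled on Rodin–Sullivan [RS] and on Zalcman's rescaling lemma. Section 7 follows [K2, K3].

### 1.4. Standard inputs

Let $(Ku)(x^\circ)=u(x)+u(x+e_1)+u(x+e_2)-d\,u(x+e_1+e_2)$. Let $g(b,w)$ be the inverse of the restriction of $K$ to $V$, extended by zero.

**(F1)** [K1] The edges $w_ib_i$ all lie in $M$ with probability $\prod K(w_i,b_i)\det g(b_i,w_j)$.

**(F2)** [KOS] Put $P(t)=1+t_1+t_2-dt_1t_2$. The same formula holds for $\mu_z$ with the kernel
$$g_z(x,y^\circ)=\oint\!\!\oint_{|t_i|=|z_i|}\frac{t^{x-y}}{P(t)}\frac{dt_1dt_2}{(2\pi i)^2t_1t_2}.$$
The map $\Lambda_z(x)=(1+z_1)x_1-(1+z_2)x_2$ is an orientation-preserving isomorphism $\mathbb R^2\to\mathbb C$, and
$$g_z(x,0^\circ)=\operatorname{Re}\frac{\mathbf z^x}{\pi i\Lambda_z(x)}+O(|\mathbf z^x||x|^{-2}).$$
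The only zeros of $P$ on the torus are $\mathbf z,\bar{\mathbf z}$. By Fourier transform, a real solution of $Ku=0$ with $u/|\mathbf z^x|$ of polynomial growth equals $\operatorname{Re}(\mathsf p(x)\mathbf z^x)$. Here $\mathsf p$ is a polynomial with leading part $c\Lambda_z^k$.

**(F3)** [CKP, S] A square of size $N$, whose boundary height is within $o(N)$ of a plane of slope $\mathbf s(z)$, has entropy per site tending to that of $\mu_z$. Among translation-invariant measures of mean slope $\mathbf s(z)$, $\mu_z$ uniquely maximizes entropy. It is extremal among all Gibbs measures [S, Chapter 9].

**(F4)** [CEP] Heights are stochastically monotone in the boundary values. At distance $O(n)$ from the boundary, $\mathbb P(|H-\mathbb EH|>t\sqrt n)\le2e^{-ct^2}$.

**(F5)** [AIM] If $z$ is locally bounded in $\mathbb H$, continuous $W^{1,2}_{loc}$ solutions of $\mathcal Df=0$ are holomorphic in isothermal coordinates. These coordinates are smooth if $\mathcal Dz=0$. If $z$ ranges in a compact subset of $\mathbb H$, Liouville's theorem holds on $\mathbb R^2$.

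A point reflection exchanges the colours and preserves $K$. So every statement about black functions has a white counterpart.

## 2. Signs and the commutator

Let $\kappa(w,b)=-\kappa(b,w)$ be $-1$ on special edges and $1$ otherwise. The counterclockwise product of $\kappa$ around each face is $-1$. By Euler's formula, the product around a disc made of faces, with $k$ interior vertices, is $(-1)^{k+1}$.

A *chord* drawn inside a face has a unique sign $\kappa$ that preserves this property. Throughout, $e\in\{\pm e_1,\pm e_2\}$. For diagonals of lattice faces one finds
$$\kappa(b,b+e)=\sigma_e=-\kappa(w,w+e),\qquad \sigma_{e_1}=\sigma_{-e_2}=1,\quad\sigma_{-e_1}=\sigma_{e_2}=-1.$$
Note that $\sigma_e=\operatorname{sgn}\operatorname{Im}\mathbf z^e$.

The bounded faces of $V$ are lattice faces; we call them *inner*. Let $(v_p)_{p\in\mathbb Z}$ be the counterclockwise walk along the outer face, with period $m$. Define signs by $\epsilon_{p+1}=\kappa(v_{p+1},v_p)\epsilon_p$. Since $|V|$ is even, Euler's formula gives $\epsilon_{p+m}=-\epsilon_p$. For $p<q<p+m$, the outer chord running alongside the walk from $p$ to $q$ has sign $-\epsilon_p\epsilon_q$. For white $v_p$ and black $v_q$ put
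$$A_p=\epsilon_p\,g(\cdot,v_p),\qquad B_q=\epsilon_q\,g(v_q,\cdot).$$

Suppose $y^\circ$ and $y^\circ+e_1$ lie on an inner face. A *source pair* is $F^y=(g(\cdot,y^\circ),g(\cdot,y^\circ+e_1))^T$, or its image under a real matrix of positive determinant. These two white vertices are its *sources*.

**Lemma 1.**

(a) $\epsilon_p\epsilon_q\,g(v_q,v_p)\le0$ for $p<q<p+m$.

(b) Let $F$ be a source pair, or $(A_p,A_{p'})^T$ with $p\le p'\le p+m$. Then $\sigma_e\det(F(b),F(b+e))\ge0$ on every inner face, except possibly the face between the two sources.

(c) For diagonals of inner faces, the nonzero vectors $(A_p(b),A_p(b+e_1))$ turn monotonically counterclockwise, by $\pi$ per period. The nonzero vectors $(B_q(w),B_q(w+e_1))$ do the same clockwise.

*Proof.* Add one chord, or two noncrossing chords, and apply Kasteleyn's Pfaffian theorem. The matchings that use the chords, counted and divided by the number of matchings of $V$, give
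$$\kappa(w,b)g(b,w)\ge0,\qquad-\kappa(b,b')\kappa(w,w')\det\begin{pmatrix}g(b,w)&g(b,w')\\ g(b',w)&g(b',w')\end{pmatrix}\ge0 .$$
This proves (a), (b) and the white counterpart of (b).

Consider the vectors $(B_q(w),B_q(w+e_1))$. They span $\mathbb R^2$. Otherwise a nontrivial combination of $g(\cdot,w)$ and $g(\cdot,w+e_1)$ would vanish on the boundary. It would then be a finitely supported solution of $Ku=c_0\delta_w+c_1\delta_{w+e_1}$ on the whole lattice. So $P$ would divide a nonzero polynomial in $t_1$, which is impossible.

During the period following a nonzero vector $v$, the determinant inequality confines the vectors to a closed half-plane. It also makes their angle monotone, except possibly for a jump back from $\pi$ to $0$. Such a jump gives directions $v,-v,v,-v$ within one period, which is incompatible with any vector not parallel to $v$. The case of $A_p$ is symmetric. ∎

Let $S_eu(v)=u(v+e)$ if $v,v+e\in V$ have a common neighbour in $V$, and $S_eu(v)=0$ otherwise. On $V$ put
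$$E_e=KS_e-S_eK,\qquad C_e=S_eg-gS_e=gE_eg.$$

**Lemma 2.** We have
$$C_e=\sigma_e\sum_jA_{p_j}\otimes B_{q_j},\tag{2.1}$$
with one term for each nonzero entry of $E_e$. Here $|p_j-q_j|\le3$, and both $p_j$ and $q_j$ increase weakly through one period.

*Proof.* We have $E_e(w,b)=K(w+e,b)\,[S_e(b-e,b)-S_e(w,w+e)]$. A nonzero entry is of one of two types:

- type I: $w+e\notin V$ and $S_e(b-e,b)=1$;
- type II: $b-e\notin V$ and $S_e(w,w+e)=1$.

Use coordinates in which the edges are unit horizontal and vertical steps, $w=(0,0)$ and $e=(1,1)$. Up to reflection, $b=(0,1)$ or $b=(2,1)$. If $b=(0,1)$, the edge $wb$ borders the outer face on the side of the missing vertex. If $b=(2,1)$, the boundary walk, in one of its directions, contains the path
$$(0,0),(1,0),(2,0),(2,1)\ \text{ (type I)},\qquad(0,0),(0,1),(1,1),(2,1)\ \text{ (type II)}.\tag{2.2}$$
So each entry gives an arc of the walk, from $w=v_p$ to $b=v_q$, all of whose steps have positive scalar product with $e$.

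Close this arc through the missing vertex, using one diagonal and one edge. The result is a triangle or a pentagon with no interior vertex. Its product of signs is $-1$. In either orientation this says
$$\kappa(w,w+e)\kappa(w+e,b)\epsilon_p\epsilon_q=-1\ \text{ (I)},\qquad \kappa(w,b-e)\kappa(b-e,b)\epsilon_p\epsilon_q=-1\ \text{ (II)}.$$
In both cases $E_e(w,b)=\sigma_e\epsilon_p\epsilon_q$.

Suppose two entries had $p<p'$ and $q>q'$. Then $(q-p)-(q'-p')\ge4$, so their arcs would traverse a common step of the walk in opposite directions. The scalar product with $e$ forbids this. Hence the entries can be ordered as stated. ∎

A *cone function* is a sum $\sum_{p_0\le p\le p_0+m}c_pA_p$ with all $c_p\ge0$. For diagonals of inner faces, Lemma 1(c) and Cauchy–Binet give:

**(C1)** The minor of $C_e$ on $\{b,b+e_1\}\times\{w,w+e_1\}$ is $\le0$.

**(C2)** Every real combination of $C_e(\cdot,w)$ and $C_e(\cdot,w+e_1)$ is a cone function.

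Inequality (C1) is the discrete Schwarz–Pick inequality; see (5.4).

## 3. An argument principle and a valence bound

The *cell* of a vertex is the dual square around it. A *rim* is a square circuit of white vertices with steps $e$. Its *box* $Q$ is the union of the cells of the vertices strictly inside it. We use only rims that lie in $V$ together with their neighbours, so all vertices of $Q$ lie in $V$.

An $\mathbb R^2$-valued black function $F$ is a *frame* where $KF=0$ and the inequalities of Lemma 1(b) are strict. The *coefficient* $f=f_u\in\mathbb R^2$ of a real black function $u$ is defined on each face by requiring $u(b)=f\cdot F(b)$ at both of its black vertices. Extend $f$ piecewise linearly, cutting each cell along its vertical diagonal. The cell of a black vertex $b$ is mapped into the line $\{c:c\cdot F(b)=u(b)\}$.

Let $\operatorname{sc}_w(u)$ be the number of cyclic sign changes of $\kappa(w,b)u(b)$ around $w$. Call $w$ a *vortex* if these four values are nonzero and $\operatorname{sc}_w(u)=4$.

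**Lemma 3.**

(a) The image of the boundary of the cell of $w$ winds $1-\frac12\operatorname{sc}_w(u-c\cdot F)$ times around a generic point $c$.

(b) If $Ku(w)=0$, the two triangles of this cell have images of nonpositive signed area. The total area is negative unless $f$ is constant on the cell.

(c) If $Ku=0$ in a box $Q$, each point of $f(Q)$ lies on $f(\partial Q)$ or has negative winding number with respect to it. In particular, linear functions of $f$ obey the maximum principle.

*Proof.* Number the neighbours $x,\ x+e_1,\ x+e_1+e_2,\ x+e_2$ of $w=x^\circ$ from 1 to 4. Put $[ij]=\det(F_i,F_j)$, so that $[12],[43]>0>[23],[14]$.

(a) The sides of the image lie on lines with normals $\kappa_iF_i$. These normals turn once counterclockwise, in steps less than $\pi$. Deform them to the coordinate directions, keeping the signs of $\kappa_i(u_i-c\cdot F_i)$ fixed. The winding number does not change, and for a rectangle the formula is immediate.

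(b) After subtracting some $c\cdot F$ we have $(u_i)=(0,0,t,dt)$. With $J$ the rotation by $\pi/2$,
$$f_{12}=0,\qquad f_{23}=\frac{tJF_2}{[23]},\qquad f_{34}=\frac{tJ(F_1+F_2)}{[34]},\qquad f_{41}=\frac{dtJF_1}{[14]}.\tag{3.1}$$
The doubled areas are $t^2[12]/([43][23])$ and $dt^2[12]/([43][14])$.

(c) By (b), the closed set described in (c) contains the image of every white cell on which $f$ is nonconstant. The image of a black cell is covered by the images of its sides. So only finitely many points of $f(Q)$ lie outside that set. Since $f(Q)$ is connected, none do. ∎

**Lemma 4.** Let $u$ be a cone function $u_0$ plus a combination of $k$ columns $g(\cdot,w_i)$. Call the $w_i$ its sources.

(a) $u$ has at most $k$ vortices.

(b) Let $F$ be a frame on a box $Q$, with $f_u\ne0$ on $\partial Q$. Let $k'$ sources lie outside $Q$. The winding number of $f_u(\partial Q)$ about $0$ is at least $-k'$. It is at least $1-k'$ if $u_0=0$.

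*Proof.* If $u_0=\sum c_pA_p\neq0$, add a black vertex $b_*$ in the outer face. Join it to the corners $v_p$ with signs $\kappa(v_p,b_*)=\epsilon_p$ and weights $c_p$, and put $u(b_*)=-1$. The new bounded faces have sign product $-1$, and now $Ku=0$ except at the sources.

Fix a perfect matching of $V$. Choose a set of black vertices, containing $b_*$ if it is present, and give each a sign. Let $\Gamma$ be a component of the graph induced by these vertices and their partners in the matching.

The vertices inside a bounded face of $\Gamma$ are matched among themselves, so the face has sign product $-1$. This means that at least one of its white corners is not a sign change. The number of white corners of $\Gamma$ equals its number of edges. By Euler's formula,
$$\sum_{w\in\Gamma}\operatorname{sc}_w\le\#\text{edges}-\#\text{bounded faces}=\#\text{vertices}-1.$$
Each $\operatorname{sc}_w$ is even. So $\sum_{w\in\Gamma}(\operatorname{sc}_w-2)\le0$, and this sum is $\le-2$ if $b_*\notin\Gamma$.

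For (a), choose the support of $u$, with the signs of $u$. Every included white vertex other than a source has $\operatorname{sc}_w\ge2$, and every vortex is included. Sum over the components.

For (b), also include all black vertices of $Q$, with the signs of $u-c\cdot F$ for a small generic $c$. Suppose a white vertex outside $Q$ is matched into $Q$. One of the two faces beside its matched edge has both black vertices joined to it with weight 1. This face lies on $\partial Q$, so $u$ is nonzero at one of them. Hence again $\operatorname{sc}_w\ge2$ at the included non-sources outside $Q$. Apply the inequality to the component containing $Q$, and use Lemma 3(a). ∎

Call $u$ *elementary* if it is a multiple of a column of $g$, or a real combination of the components of a source pair.

**Corollary 5.** Let $u$ be a column of $g$ with source outside $Q$, and let $f_u\neq0$ on $\partial Q$. Then the winding number about $0$ is zero, so $|f_u|\ge\min_{\partial Q}|f_u|$ in $Q$. The same holds for a combination $u$ of $F^y=(u_1,u_2)^T$ with sources outside $Q$, provided also $f_{u_1}\ne0$ on $\partial Q$.

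*Proof.* The first claim follows from Lemmas 3 and 4(b). For the second, $\det(f_{u_1},f_u)$ has one weak sign on faces, by Lemma 1(b). It is affine along dual edges, since both vectors move in the same direction. So the two winding numbers agree. ∎

## 4. Length–area estimates

A source pair $F$ is *elliptic* at a white vertex $w\in V$, with *parameter* $(z,\rho)\in\mathbb H\times(-\mathbb H)$, if for some $a\neq0$
$$F(b)=\operatorname{Re}\big(a\,\mathbf z^b(1,\rho)^T\big)\quad\text{at the four neighbours }b\text{ of }w.$$
It is then a frame on the cell of $w$. A change of basis acts on $\rho$ by a hyperbolic isometry.

Let $Z_e$ be the matrix whose rows are the coefficients of the components of $S_eF$. If $w$ is elliptic, then on the face $w-e/2$ we have $Z_e(1,\rho)^T=\mathbf z^e(1,\rho)^T$. This identifies parameters with the open convex set of matrices for which the quadratic form $\sigma_e\det(v,Z_ev)$ is positive definite. Conversely, if $KF(w)=0$ and $Z_e$ on that face lies in this set, then $F$ is elliptic at $w$.

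Fix a compact set $\mathcal K$ of parameters. Let $\mathcal E$ be the set of white vertices that are elliptic with parameter in $\mathcal K$. Constants in this section never depend on $V$.

Let $u$ be as in Lemma 4, with $k\le4$. Then
$$\sum\min\big(1,\operatorname{diam}f_u(\text{cell of }w)\big)^2\le C(\mathcal K,R).\tag{4.1}$$
The sum is over those $w\in\mathcal E$ with $Ku(w)=0$ whose cell image meets $\{|c|\le R\}$. Indeed, by (3.1) each image consists of one or two triangles of comparable size, with angles bounded below. A generic point $c$ of the image makes $w$ a vortex of $u-c\cdot F$. By Lemma 4(a), the images cover almost every point a bounded number of times. Comparing areas in $\{|c|\le R+1\}$ gives (4.1).

We also use the following consequence of Cauchy–Schwarz.

**(LA)** Suppose $\sum\ell(w)^2\le C$ and $\theta r\geq1$. Among the concentric rims of radius between $2\theta r$ and $r/2$, one has $\sum_{\rm rim}\ell\le C'/\sqrt{\log(1/\theta)}$.

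For $w\in\mathcal E$, put $\ell(w)=1$ if some $w+e$ is a source or lies outside $V$. Otherwise put $\ell(w)=\max_e\min(1,\operatorname{diam}Z_e(\text{cell of }w))$. If $\ell(w)$ is small, the four vertices $w+e$ are elliptic, with parameters within $C\ell(w)$ of that of $w$.

**Lemma 6.**

(a) (Energy.) $\sum_{w\in\mathcal E}\ell(w)^2\le C(\mathcal K)$.

(b) (Filling.) Suppose a rim is elliptic and its box $Q$ contains no source. Then $F$ is a frame on $Q$, and each function $v'\cdot Z_{e_1}v$ obeys the maximum principle on $Q$.

(c) (Continuity.) For each $\delta>0$ there is $\theta=\theta(\mathcal K,\delta)>0$ with the following property. Suppose $r\ge1/\theta$, the ball $\mathbb B(x,r)$ contains no source, and a path in $\mathcal E$ joins $\mathbb B(x,\theta r)$ to the outside of $\mathbb B(x,r)$. Then all white vertices of $\mathbb B(x,\theta r)$ are elliptic, with parameters within $\delta$ of one point of $\mathcal K$.

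In (c) we do not assume that the ball lies in $V$. This is why the boundary needs no regularity.

*Proof.* (a) If $w+e\notin V$, the two black vertices on the face between $w$ and $w+e$ are consecutive black vertices of the boundary walk. The lines spanned by $F$ at them make an angle bounded below. By Lemma 1(c) this happens a bounded number of times. At the remaining $w$ not next to a source, apply (4.1) to the components of $S_eF$. This is allowed by (C2).

(b) Take coefficients with respect to an exact plane frame $\operatorname{Re}(\mathbf z^b(1,\rho)^T)$. Every nonzero combination of the components of $F$ has nonzero coefficient on $\partial Q$. By Corollary 5 the same is true in $Q$. So the inequalities of Lemma 1(b) are strict in $Q$. Now apply Lemma 3(c) to $v'\cdot S_{e_1}F$, in the frame $F$.

(c) Apply (a) to a compact neighbourhood of $\mathcal K$, and use (LA). The resulting rim meets the path. Following the rim from a meeting point shows that it is entirely elliptic and that $Z_{e_1}$ is nearly constant on $\partial Q$. Conclude by (b). ∎

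**Lemma 7.** Suppose all white vertices of $\mathbb B(x,r)$ lie in $\mathcal E$, and $u$ is elementary with no source there. For $\delta>0$ there is $\theta=\theta(\mathcal K,\delta)$ such that $|f_u-f_u(x)|\le\delta|f_u(x)|$ on $\mathbb B(x,\theta r)$, provided $r\ge1/\theta$.

*Proof.* We first show that $\max|f_u|\le2\min|f_u|$ on $\mathbb B(x,\theta r)$ for small $\theta$. If not, scale $u$ so that $\min<1<2<\max$. By (4.1) and (LA), some box $Q$ containing this ball has $f_u(\partial Q)$ inside $\{|c|<2\}$ or inside $\{|c|>1\}$. The first case contradicts Lemma 3(c), and the second contradicts Corollary 5.

For a combination of $u_1,u_2$, treat $u_1$ first and shrink the ball. Then either $f_{u_1}$ has no zeros and Corollary 5 applies, or $u_1=0$ and $u$ is locally a multiple of $u_2$.

Now normalize $|f_u(x)|$ to be 1, unless it is zero. A second use of (4.1), (LA) and Lemma 3(c) makes the oscillation small. ∎

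Given $z$, define the *amplitude* $\hat u(x)\in\mathbb C$ by $u(x+ke_1)=\operatorname{Re}(\hat u(x)z^k)$ for $k=0,1$. For white functions use $z^{-k}$.

**Lemma 8.** Suppose source pairs in $V_n$ are elliptic on $\mathbb B(x_n,s_n)$ with parameters in $\mathcal K$, where $s_n\to\infty$. Suppose the first parameter at $x_n$ tends to $z$.

(a) If $u_n$ is elementary and its sources recede from $x_n$, then for each fixed $\xi$
$$u_n(x_n+\xi)=\operatorname{Re}(\hat u_n(x_n)\mathbf z^\xi)+o(|\hat u_n(x_n)|).\tag{4.2}$$

(b) $g(x_n+\cdot,x_n+\cdot)\to g_z$ pointwise.

*Proof.* Take $x_n=0$. By Lemma 6(c), the normalized frames converge along subsequences to exact plane frames. Lemma 7 then gives (a).

For (b), fix $w$ and let $u=g(\cdot,w)$. Chaining Lemma 7 outward gives $|f_u(x)|\le N_n(1+|x|)^C$ for $|x|\le s_n/2$. Here $N_n$ is the maximum of $1$ and of $|f_u|$ on a fixed large ball. By (F2), every subsequential limit of $u/N_n$ has the form
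$$\lambda g_z(\cdot,w)+\operatorname{Re}(\mathsf p\,\mathbf z^x),\qquad\lambda=\lim1/N_n,$$
and this limit is not zero.

Suppose $\mathsf p\ne0$ has degree $k$. On large boxes, $f_1+\rho f_2$ is then asymptotic to a multiple of $\Lambda_z^k$. Since $\operatorname{Im}\rho<0$, $f$ has winding number $-k\le0$. But Lemma 4(b) makes it at least 1. So $\mathsf p=0$ and $\lambda>0$, and $u\to g_z(\cdot,w)$. ∎

## 5. The inverse Kasteleyn matrix in a regular region

Fix domains $V_n$ and a scale $r_n\to\infty$. We pass to subsequences freely. Limit functions are evaluated at the rescaled position $x/r_n$ of a lattice point $x$.

A sequence $x_n$ is *regular* if each subsequence has a further one along which $g(x_n+\cdot,x_n+\cdot)\to g_z$ for some $z\in\mathbb H$. An open set is *regular* if all sequences with $x_n/r_n$ in a compact subset of it are regular. By a diagonal argument over rational discs, we may assume that there is a largest regular set, and that it does not grow along subsequences.

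By (F2), the source pair of $g_z$ is elliptic far from its sources, with parameter tending to $(z,1/z)$. So Lemma 8 applies at every regular sequence: use a source pair that recedes slowly.

**Lemma 9.** Suppose source pairs $F_n$ are elliptic on an open set $O$, with locally bounded parameters. Along a subsequence the parameters converge locally uniformly to $(z,\rho)$, with $\mathcal Dz=\mathcal D\rho=0$.

Let $O$ be connected, and let $u_n$ be elementary, with no sources in $O$ and not vanishing there. After multiplication by constants, the ratio of $\hat u_n$ to the amplitude of the first component of $F_n$ has a subsequence converging to a nowhere zero holomorphic function.

*Proof.* Let $f$ be a row of $Z=Z_{e_1}$, or the normalized $f_{u_n}$. By Lemmas 6 and 7 and by (4.1), it is locally bounded, asymptotically equicontinuous, and of locally bounded energy. Write $f(x)$ for its value on the face between $x$ and $x+e_1$, and let $u$ be the solution it represents.

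In an exact plane frame, $(1,\rho)\cdot f(x)=\hat u(x)/(a\mathbf z^x)$. So $K\hat u=0$ and $P(\mathbf z)=0$ give
$$\sum_\xi K(0^\circ,\xi)\,\mathbf z^\xi\,(1,\rho)\cdot\big(f(x+\xi)-f(x)\big)=0.$$
On bounded windows our frame is within relative error $o(1)$ of a plane frame. Subtracting $f(x)\cdot F$ from $u$ shows that the identity still holds, up to $o(1)$ times the oscillation of $f$ on the window. Weak $L^2$ limits therefore satisfy $(1,\rho)\cdot\mathcal Df=0$.

Apply $\mathcal D$ to $Z(1,\rho)^T=z(1,\rho)^T$. This gives
$$\mathcal D\rho\,(Z-z)(0,1)^T=\mathcal Dz\,(1,\rho)^T.$$
The vector $(Z-z)(0,1)^T$ is a nonzero multiple of $(1,\bar\rho)^T$. Hence $\mathcal D\rho=\mathcal Dz=0$, and then $\mathcal D(f_1+\rho f_2)=0$. ∎

For a kernel $\mathsf k$, define amplitudes $\mathsf k^\pm(x,y)$ by
$$\mathsf k(x+ie_1,y^\circ+je_1)=\operatorname{Re}\big[z(x)^i\big(\mathsf k^+z(y)^{-j}+\mathsf k^-\bar z(y)^{-j}\big)\big],\qquad i,j\in\{0,1\}.$$

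**Proposition 10.** Let $U$ be connected and regular. Then the local parameter $z$ converges to a holomorphic function on $U$. Moreover, there are boundary amplitudes $a=\hat A_p$ and $a^*=\hat B_q$, rescaled by constants, such that the following hold locally uniformly.

(a) $|g(x,y^\circ)|\le C|a(x)/a(y)|\,(1+|x-y|)^{-1}$.

(b) Off the diagonal,
$$\frac{r_ng^+}{a(x)a^*(y)}\to\gamma^+,\qquad\frac{r_ng^-}{a(x)\overline{a^*(y)}}\to\gamma^-.$$
Both limits are holomorphic in $x$. In $y$, $\gamma^+$ is holomorphic and $\gamma^-$ is antiholomorphic.

(c) $aa^*$ has a continuous nonzero limit. As $x\to y$, $\gamma^-$ stays bounded and $\gamma^+\sim[\pi i\,(\lim aa^*)(y)\,\Lambda_z(x-y)]^{-1}$.

(d) $\gamma^+\neq0$, and $\psi=\gamma^-/\gamma^+$ satisfies $|\psi|<1$.

*Proof.* *Step 1: frames on the scale $r_n$.* Fix $y\in U$. Every nonzero combination of $F^y$ has nonzero amplitude at a large fixed distance from $y$. By (4.2) this propagates through $U$. So $F^y$ is elliptic on compact subsets of $U\setminus\{y\}$. There $z$ stays in a compact set, and $\rho$ has hyperbolic increments $o(1)$.

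Suppose the hyperbolic oscillation of $\rho$ is unbounded on a compact subset of a disc $\Delta\Subset U\setminus\{y\}$. Let $s(x)$ be the distance from $x$ to the nearest point where $\rho$ has moved by hyperbolic distance 1. Choose $x_n$ minimizing $s(x)/\operatorname{dist}(x,r_n\partial\Delta)$. This minimum tends to $0$, while $s(x_n)\to\infty$.

Rescale by $s(x_n)$ and change basis so that $\rho(x_n)=-i$. The parameters are now locally bounded on all of $\mathbb R^2$. Lemma 9 gives a nonconstant holomorphic $\rho:\mathbb R^2\to-\mathbb H$, contradicting Liouville's theorem.

So Lemma 9 applies near every point of $U$, and so does its white counterpart. By Lemma 1(c), some $A_p$ and some $B_q$ are nonzero on $U$. These define $a$ and $a^*$.

*Step 2: the pole.* Let $u=g(\cdot,y^\circ)$. Let $X_1,X_2$ be coordinates centered at $y$, taking the same values at $x$ and $x^\circ$. Put
$$D=X_1(1+S_{e_1})-X_2(1+S_{e_2}).\tag{5.1}$$
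Away from the boundary, $KD=(D+S_{e_1}-S_{e_2})K$. The operator in parentheses annihilates $\delta_{y^\circ}$. So $u'=Du$ solves $Ku'=0$, even at $y^\circ$.

At bounded distance from $y$, $u'$ tends to $Dg_z$. By (F2) this equals $\operatorname{Re}(\mathbf z^{x-y}/\pi i)$. At distances tending to infinity, (4.2) gives $\hat u'=(1+o(1))\Lambda_{z(x)}(x-y)\hat u$. So $u'$ satisfies (4.2) everywhere, with nonzero amplitude.

Take a frame near $y$ from Step 1, with sources elsewhere. The coefficient $f_{u'}$ has no zeros, so it has winding number zero on boxes. By Lemma 3(c), $|f_{u'}|$ on a small macroscopic box lies between its extreme values on the boundary. These values are comparable, by Lemma 7.

Thus $\Theta_n=\pi i\,\hat u'(x)\,a(y)/a(x)$ is bounded above and below, and $\Theta_n(y)\to1$. Away from $y$ it converges to a bounded holomorphic function $\Theta$; note that $\Lambda_{z(x)}(x-y)$ is holomorphic. The singularity at $y$ is removable. The maximum principle on shrinking boxes makes the convergence uniform near $y$. Hence
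$$\hat u(x)=\frac{a(x)}{a(y)}\cdot\frac{\Theta(x)+o(1)}{\pi i\,\Lambda_{z(x)}(x-y)},\qquad\Theta(y)=1,\quad\Theta\ne0,\tag{5.2}$$
whenever $|x-y|\to\infty$. This proves (a).

*Step 3: the limits.* At macroscopic separation, (5.2) and its white counterpart show that $r_n(|g^+|+|g^-|)$ is comparable both to $|a(x)/a(y)|$ and to $|a^*(y)/a^*(x)|$. So we may normalize $|aa^*|$ to be locally bounded above and below. Lemma 9, applied in each variable, gives (b).

Along a subsequence, $\overline{a^*(y)}/a^*(y)\to\vartheta$ and $a(y)a^*(y)$ converges. Apply (5.2) to the sources $y^\circ$ and $y^\circ+e_1$. It shows that
$$\gamma^++\vartheta\gamma^-\quad\text{and}\quad\gamma^++\vartheta\,\frac{z(y)}{\bar z(y)}\,\gamma^-$$
have no zeros and have the same pole, namely the one in (c). Since $z\neq\bar z$, (c) follows. The limit of $aa^*$ is determined by $\gamma^+$, so it does not depend on the subsequence or on the lattice approximation of $y$.

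Lemma 1(b) gives $|\gamma^-|\le|\gamma^+|$, so $\gamma^+\ne0$. Since $\psi(y,y)=0$, the maximum principle gives (d). ∎

In the same normalization, $C_e^\pm$ converge off the diagonal to
$$(\mathbf z(x)^e-\mathbf z(y)^e)\gamma^+\quad\text{and}\quad(\mathbf z(x)^e-\bar{\mathbf z}(y)^e)\gamma^-.\tag{5.3}$$
So (C1) becomes
$$\left|\frac{z(x)-z(y)}{z(x)-\bar z(y)}\right|\le|\psi(x,y)|.\tag{5.4}$$
The second parameter of $F^y$ tends to
$$\rho=\frac{z(y)^{-1}+\vartheta\psi\,\bar z(y)^{-1}}{1+\vartheta\psi}.\tag{5.5}$$

**Proposition 11.** Let $U\ne\mathbb R^2$ be a component of the largest regular set. Then there is a conformal isomorphism $\phi:U\to\mathbb H$. After multiplying $a$ and $a^*$ by nowhere zero holomorphic functions, we have $\pi i\,aa^*\Lambda_z(dx)\to d\phi$ and
$$g(x,y^\circ)=\frac1{r_n}\operatorname{Re}\left[\frac{a(x)a^*(y)}{\zeta-\omega}+\frac{a(x)\overline{a^*(y)}}{\zeta-\bar\omega}\right]+o\!\left(\frac{|a(x)a^*(y)|}{r_n}\right).\tag{5.6}$$
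Here $\zeta=\phi(x)$ and $\omega=\phi(y)$, and the estimate is locally uniform off the diagonal.

*Proof.* Fix $y$ and $c<1$. Let $U_c$ be the component of $\{|\psi(\cdot,y)|<c\}$ containing $y$. By (5.4) and (5.5), the parameters of $F^y$ on $U_c$ stay in one compact set. Lemmas 6(c) and 8 then give a regular neighbourhood of every point of $\overline{U_c}$. So $\overline{U_c}\subset U$. In particular $\psi\not\equiv0$, since $U$ is not closed.

Suppose $U_c$ is unbounded. By Lemma 6(a) and (LA), there are rims around $y$, of arbitrarily large macroscopic radius, that meet $U_c$ and have nearly constant parameter. By Lemma 6(c), the limiting square curves lie in $U$. Choose $y'\in U$ outside such a square and apply Lemma 6(b) to $F^{y'}$. The upper bounds on $Z_{e_1}$ and the positive lower bounds on $\det(v,Z_{e_1}v)$ extend inside, so the inside is regular. This gives $U=\mathbb R^2$, a contradiction. Hence $\psi:U_c\to\{|\cdot|<c\}$ is proper.

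Next we show that $\gamma^-(\cdot,y)$ has no zeros. The columns of $C_{e_1}$ at $y^\circ$ and $y^\circ+e_1$ are cone functions. By Lemma 4(b) on small boxes, each of their limiting amplitudes is zero-free or identically zero. These two limits are independent combinations of the functions (5.3). At a zero of $\gamma^-$, both functions (5.3) vanish, by (5.4). They would then vanish identically, contradicting $\psi\not\equiv0$.

So $\psi(\cdot,y)$ has just one zero, at $y$, and it is simple. Each of the proper maps above has degree one. Therefore $\psi(\cdot,y)$ is an isomorphism from $U$ onto the unit disc $\mathbb D$.

Choose $\phi$. Then $\psi=c(y)(\zeta-\omega)/(\zeta-\bar\omega)$ with $|c(y)|=1$. The function $N=(\zeta-\omega)\gamma^+$ is holomorphic and nonzero, while $c(y)N$ is antiholomorphic in $y$. So $N(x,y)/N(x_0,y)$ does not depend on $y$, and $N=\lambda(x)\lambda^*(y)$. The antiholomorphic function $c\lambda^*$ has modulus $|\lambda^*|$, so it is a constant multiple of $\overline{\lambda^*}$. Rescale $\lambda,\lambda^*$ so that this constant is 1, and absorb them into $a,a^*$. ∎

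## 6. Local statistics

**Lemma 12.** If the matching seen from $x_n$ converges in law to $\mu_z$, then $g(x_n+\cdot,x_n+\cdot)\to g_z$.

*Proof.* Use induction on the distance from $w$ to $b$ along edges of weight 1. Let $w=w_0,b_1,w_1,\dots,w_{k-1},b_k=b$ be a geodesic. The probability of the edges $w_{i-1}b_i$ is a determinant in which every entry except $g(b,w)$ has smaller distance. Up to sign, the cofactor of $g(b,w)$ is the probability of the edges $w_ib_i$.

That probability is positive under $\mu_z$. Indeed, the geodesic extends to a bi-infinite one whose translates partition the lattice, so the pattern extends to a matching of the lattice. Because the slope is interior, its height function extends to typical boundary values on a large square. Now use the Gibbs property. ∎

We need one fact from function theory.

**Lemma 13.** Let $\alpha,\beta$ be nowhere zero holomorphic functions on $\mathbb D$, with $|\alpha(0)|=|\beta(0)|=1$. Suppose $\operatorname{Re}[(1-\zeta\bar\omega)\alpha(\zeta)\overline{\beta(\omega)}]\ge0$ for all $\zeta,\omega$. Then $\alpha=\beta$ and $|\alpha'(0)|\le1$. Equality holds only if $\alpha=\alpha(0)/(1-s\zeta)$ with $|s|=1$.

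*Proof.* For suitable branches, $|\arg\alpha(\zeta)-\arg\beta(\omega)+\arg(1-\zeta\bar\omega)|\le\pi/2$. So $\arg\alpha$ and $\arg\beta$ are bounded and have boundary values. Put $\mathsf a(t)=\arg\alpha(e^{it})+t/2$, and define $\mathsf b$ likewise.

The inequality gives $0\le\mathsf a(t)-\mathsf b(t')\le\pi$ for almost all $t'<t<t'+2\pi$. Since $\mathsf a(t+2\pi)=\mathsf a(t)+\pi$, we get $\mathsf a(t)\ge\mathsf b(t')$ for $t>t'$, and $\mathsf a(t)\le\mathsf b(t')$ for $t<t'$. So $\mathsf a=\mathsf b$ almost everywhere, and this function is nondecreasing.

Finally, $\alpha'(0)/\alpha(0)=\frac1\pi\int e^{-it}d\mathsf a$, and $d\mathsf a/\pi$ is a probability measure on the circle. Equality forces it to be a point mass. ∎

**Proposition 14.** Let $V_N$ be domains obtained from the lattice square $\{|v|_1\le N\}$ by deleting vertices of its outermost layer. Suppose the boundary height is within $o(N)$ of a plane of slope $\mathbf s(z)$. Then the matching seen from the origin converges to $\mu_z$.

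*Proof.* *Step 1: most points.* View the matching from a uniformly random point. Any limit law is translation invariant, with mean slope $\mathbf s(z)$. By subadditivity and concavity of entropy, and by (F3), its entropy is at least that of $\mu_z$. So it equals $\mu_z$.

The law seen from the random point, regarded as a random measure, converges along subsequences to a random Gibbs measure with mean $\mu_z$. By extremality, this measure equals $\mu_z$ almost surely.

Let $\delta_N(x)$ be the distance from $\mu_z$ of the law seen from $x$, in a bounded metric for local convergence. We have shown that its average tends to zero. By the Hardy–Littlewood maximal inequality, there are points $y_N=o(N)$ such that the averages of $\delta_N$ over all balls $\mathbb B(y_N,r)$, $r\le N/4$, tend to zero uniformly. Center the coordinates at $y_N$. By Lemma 12, $y_N$ is regular. On any regular region within these balls, at any scale, the local parameter is the constant $z$.

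*Step 2: the scale.* Fix a small $\delta>0$. Choose $R$ so that the source pair of $g_z$ has parameter within $\delta/2$ of $(z,1/z)$ outside $\mathbb B(0,R)$. Let $r_N$ be the distance to the nearest white vertex outside this ball at which $F^{y_N}$ fails to be elliptic with parameter within $\delta$ of $(z,1/z)$. Then $r_N\to\infty$ and $r_N=O(N)$.

At scale $r_N$, Lemmas 6(c) and 8 show that the closed unit disc lies in a regular component $U$. If $r_N/N$ stays bounded below, the original origin is a regular sequence with parameter $z$, and we are done. So assume $r_N/N\to0$; we derive a contradiction.

On $U$ the function $z$ is constant. By (5.5) and the definition of $r_N$, $\psi\not\equiv0$. Liouville's theorem gives $U\ne\mathbb R^2$, so Proposition 11 applies. Identify $U$ with $\mathbb D$, and choose $a,a^*$ so that $\gamma^-=-i/(1-\zeta\bar\omega)$.

*Step 3: the boundary terms.* Discard the terms of (2.1) that vanish on $U$. Let $\alpha_j$ and $\beta_j$ be $\hat A_{p_j}/a$ and $\hat B_{q_j}/a^*$, each divided by its modulus at $\zeta=0$. These families are precompact by Lemma 9. By (2.1) and (5.3), there are weights $\tau_j>0$ such that, for $\zeta\ne\omega$,
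$$\sum_j\tau_j\alpha_j(\zeta)\beta_j(\omega)\to0,\qquad\sum_j\tau_j\alpha_j(\zeta)\overline{\beta_j(\omega)}\to\frac{c_e}{1-\zeta\bar\omega},\qquad c_e=2|\operatorname{Im}\mathbf z^e|.\tag{6.1}$$

Lemmas 1 and 2 give $\operatorname{Im}(\bar\alpha_j\alpha_k)(\zeta)\,\operatorname{Im}(\bar\beta_j\beta_k)(\omega)\ge0$. Multiply by $\tau_k$, sum over $k$, and use (6.1). It follows that every limit $(\alpha,\beta)$ of pairs $(\alpha_j,\beta_j)$ satisfies the hypothesis of Lemma 13. In particular $\alpha=\beta$. Taking $\omega=0$ and $\zeta$ small in (6.1) shows that $\sum\tau_j$ is bounded.

Let $\nu_e$ be a limit of the measures $\sum\tau_j\delta_{(v_{p_j}/N,\ \alpha_j)}$. It is a measure on pairs $(X,\alpha)$ with $|X|_1=1$, and
$$\int\alpha(\zeta)\overline{\alpha(\omega)}\,d\nu_e=\frac{c_e}{1-\zeta\bar\omega}.$$
The coefficient of $\zeta\bar\omega$ shows that $|\alpha'(0)|=1$ almost everywhere. So $\alpha=\alpha(0)/(1-s\zeta)$. The coefficients of $\zeta^k$ show that $s$ is uniformly distributed on the circle.

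The ratio of any two limits $\alpha$, even for different $e$, has imaginary part of one sign, by Lemma 1(b). For these Möbius ratios, this forces $\alpha(0)^2/s$ to be a single constant. During one period of the boundary walk, $\alpha(0)^2$ goes once monotonically around the circle. At the same time $v_p/N$ goes once around the square, monotonically up to $o(1)$. Hence $X=X(s)$ outside a countable set of values of $s$, with the same function $X(s)$ for all four $e$.

*Step 4: two identities.* With $D$ as in (5.1), direct computation on $V$ gives
$$KD-(D+S_{e_1}-S_{e_2})K=(X_1E_{e_1}+R_{e_1})-(X_2E_{e_2}+R_{e_2}).$$
Here $R_e(w,b)=K(w+e,b)1_{w+e\notin V}$ for adjacent $w,b$, and $R_e=E_e$ otherwise. For the mirror image, put $D'=-X_1(1+S_{-e_1})-X_2(1-dS_{e_2})$, and give $x^\circ$ the coordinates of $x+e_1$. Then
$$KD'-(D'+S_{-e_1}+dS_{e_2})K=(-X_1E_{-e_1}+R_{-e_1})+d(X_2E_{e_2}+R_{e_2}).$$

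We have $|R_e|\le|E_e|$, except at edges $wb$ for which both $w+e$ and $b-e$ are missing. Such an edge is a bridge. Then $K$ is block triangular, and $g(\cdot,w)\otimes g(b,\cdot)$ vanishes on $U\times U$. So these edges can be ignored.

Multiply each identity by $g$ on both sides, and evaluate at distinct points of $U$. The left sides are $O(|a(x)a^*(y)|)$. Multiply by $r_N/N\to0$, take the $(-)$ amplitude, and set $\omega=0$. This gives $\int Y(s)(1-s\zeta)^{-1}|ds|=0$ for each of the two real functions
$$Y=c_{e_1}X_1(s)+c_{e_2}X_2(s),\qquad Y=c_{-e_1}X_1(s)-d\,c_{e_2}X_2(s).$$
Both functions therefore vanish almost everywhere, so $X(s)=0$. This contradicts $|X|_1=1$. ∎

**Proof of Theorem A.** Choose $N$ with $N/n\to0$ sufficiently slowly. Condition on all dimers that cover a vertex outside the square $x_n+\{|v|_1\le N\}$. By (F4) and the differentiability of $h$ at $x$, the remaining domain satisfies the hypothesis of Proposition 14 with probability tending to one. ∎

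## 7. The free field modulo constants

Assume (H) and take $r_n=n$. By Theorem A and Lemma 12, $\mathcal L$ is regular. Conversely, no point of $\partial\Omega$ is regular. On a regular subset of $\Omega$ we have $\nabla h=\mathbf s(z)$ with $z$ continuous. So each component $U$ of $\mathcal L$ is a component of the largest regular set, and Proposition 11 applies to it.

Write $\langle H,\varphi\rangle=\int H_n(nx)\varphi(x)\,dx$.

**Proposition 15.** If $\varphi\in C_c^\infty(U)$ and $\int\varphi=0$, the centered moments of $\langle H,\varphi\rangle$ converge to those of a Gaussian of variance $G(\varphi,\varphi)$.

*Proof.* By (F1), cumulants of distinct edge indicators are signed sums of cyclic products of $g$. Insert (5.6) and expand the real parts.

A factor $a\overline{a^*}$ is multiplied by $z_i/\bar z_i+o(1)$ at each step $e_i$, and $z_i/\bar z_i\neq1$. So terms containing such a factor, or its conjugate, average to zero. The edges crossed in a step $e_i$ contribute $\frac12aa^*\Lambda_z(e_i)$ or its conjugate. In the limit this is $d\zeta/(2\pi i)$ or its conjugate.

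Summing along two disjoint paths gives
$$\operatorname{Cov}\big(H(nx)-H(nx_0),\,H(ny)-H(ny_0)\big)\to G(x,y)-G(x_0,y)-G(x,y_0)+G(x_0,y_0).$$
Fix $x_0\ne y_0$ outside the support of $\varphi$, and let the paths leave $x$ and $y$ in opposite directions. Proposition 10(a) bounds the covariance by $C(1+|\log|x-y||)$. Dominated convergence gives the variance.

For a cumulant of order $k\ge3$, write $\varphi$ as the divergence of a smooth vector field compactly supported in $U$. Up to a constant, $\langle H,\varphi\rangle$ is then a sum of edge indicators with slowly varying coefficients of size $O(1/n)$.

By Proposition 10(a), the cyclic products are dominated by $\prod|x_i-x_{i+1}|^{-1}$. This is locally integrable for $k\ge3$. The terms with repeated edges are $O(n^{-1}\log n)$. The limiting integrand is a sum of multiples of
$$\sum_{\text{cyclic orders}}\ \prod_i\frac1{\zeta_i-\zeta_{i+1}},$$
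with some variables conjugated. This sum vanishes identically for $k\ge3$, since all its residues cancel. ∎

## 8. The additive constant

It remains to show that the height in $U$ has no additional random constant.

We will reveal dimers one at a time, each covering a boundary vertex of what remains. The remainder is always a domain. Call it *typical* if its mean height is within $n^{2/3}$ of $\mathbb EH_n$ on $n\Omega$. By (F4) and Doob's inequality, all the remainders are typical, outside an event of probability smaller than any power of $n$.

Consider typical remainders that contain a fixed macroscopic disc of $U$. Along a subsequence they satisfy (H), with the same $h$ and a smaller $\Omega$. The disc then lies in a simply connected liquid component $U'\subset U$. So anything proved under (H) applies to them, and by the subsequence argument it applies uniformly.

### 8.1. A companion domain

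Let $V'$ be another domain, and let $M'$ be an independent uniform matching of it, with height $H'$. Then $M\triangle M'$ consists of loops, and of paths ending in $V\triangle V'$. Accordingly
$$H'-H=\chi+L.$$
The function $\chi$ jumps across the paths and is constant inside each loop. The function $L$ is a signed sum of indicators of the interiors of the loops. Given the unoriented curves, these signs are independent and symmetric.

**Lemma 16.** Along a subsequence there are domains $V'_n$, satisfying (H) with the same $h$, for which $\chi\in\{0,1\}$ on compact subsets of $U$. Moreover, $\mathbb E\chi$ converges on $U$ to the harmonic measure of a nontrivial arc of $\partial\mathbb H$.

*Proof.* *Case 1: $z:U\to\mathbb H$ is an isomorphism.* Take $V'=V-e_1$. Then $H'(x)=\tilde H(x+e_1)$ for an independent copy $\tilde H$ of $H$, and $\mathbb E\chi\to\frac1\pi\arg z$.

The paths do not disconnect the plane. So from any face in the bulk we can walk, without crossing them, to a first face $x$ that is not inner for both domains. No loop surrounds $x$, and the vertex $x+e_1/2$ lies in $V$. Also $H=\tilde H$ at $x$ or at $x+e_1$. So $\chi(x)$ is the increment of $H$ or of $\tilde H$ from $x$ to $x+e_1$, which is 0 or 1.

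*Case 2: otherwise.* By the Schwarz lemma, (5.4) is strict for $x\ne y$. So the limiting $2\times2$ block of $C_{e_1}$ at such points is invertible.

By (5.3), $C_{-e_1}$ has a term that does not vanish on $U$. Exchanging the colours if necessary, we may assume it has type I. This gives $A_p\ne0$ on $U$ with $v_p-e_1\notin V$. Take $p$ to be the corner facing that missing vertex. Then (2.1) gives
$$S_{e_1}A_p=\sum_j\epsilon_p\epsilon_{q_j}\,g(v_{q_j},v_p)\,A_{p_j}.$$

Take the determinant with $A_p$ on the diagonal $\{x,x+e_1\}$, and let $\Delta_j=|\det(A_p,A_{p_j})|$ there. By inspection of (2.2), the corner $p$ is not interior to any arc of $C_{e_1}$. So by Lemma 1(a) and (b), all terms have the same sign.

Let $|A_p|$ and $|B_q|$ denote $|\hat A_p/a|$ and $|\hat B_q/a^*|$ at a base point. The last observation, and the invertibility of the block, give respectively
$$\sum_j\Delta_j|g(v_{q_j},v_p)|\le C|A_p|^2|a(x)|^2,\qquad\sum_j\Delta_j|B_{q_j}|\ge\frac cn|A_p||a(x)|^2.$$
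So some $q$ has $|B_q|\neq0$ and $|g(v_q,v_p)|\le Cn|A_p||B_q|$.

Put $V'=V\setminus\{v_p,v_q\}$. Up to sign, $g(v_q,v_p)$ is the ratio of the numbers of matchings of $V'$ and $V$. If it were zero, the $2\times2$ minors obtained by adding a weight-1 edge $wb$ would vanish too. Then $A_p(b)B_q(w)=0$ on all such edges in $U$, contradicting (4.2). So $V'$ is a domain, with kernel
$$g'=g-\frac{g(\cdot,v_p)\otimes g(v_q,\cdot)}{g(v_q,v_p)}.$$
There is a single path, and $\chi$ is the indicator of one side of it.

The ratio $n|A_p||B_q|/|g(v_q,v_p)|$ is bounded below. It is also bounded above. Indeed, as in Section 7, increments of $\mathbb E\chi\in[0,1]$ equal this ratio times quantities that converge to the increments of a nonconstant harmonic function.

So the limiting amplitudes of $g'$ are
$$\frac1{\zeta-\omega}-\alpha(\zeta)\beta(\omega)\quad\text{and}\quad\frac1{\zeta-\bar\omega}-\alpha(\zeta)\overline{\beta(\omega)},$$
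with $\alpha,\beta$ holomorphic and nowhere zero. The limit $\eta$ of $\mathbb E\chi$ satisfies $d\eta=-\frac1\pi\operatorname{Im}(\alpha\beta\,d\zeta)$. Proposition 11 for $V'$ gives functions $\lambda,\lambda^*$ with
$$1-(\zeta-\omega)\alpha(\zeta)\beta(\omega)=\lambda(\zeta)\lambda^*(\omega),\qquad1-(\zeta-\bar\omega)\alpha(\zeta)\overline{\beta(\omega)}=\lambda(\zeta)\overline{\lambda^*(\omega)}.$$

The first identity gives $\lambda^*=1/\lambda$ and shows that the difference quotient of $\lambda$ factorizes. So $\lambda$ is a Möbius map and $\alpha\beta=-\lambda'/\lambda$. The second identity is then rational in $(\zeta,\bar\omega)$. Setting $\bar\omega=\zeta$ shows that $\lambda$ has real coefficients. So $\eta=\frac1\pi\arg\lambda+\text{const}$ has oscillation 1 and takes values in $[0,1]$. It is therefore the harmonic measure of an arc. ∎

### 8.2. Convergence about the median

Let $\eta=\lim\mathbb E\chi$. Choose any conformal identification of $U$ with $\mathbb D$, and let $\Delta=\{|\zeta|\le\frac12\}$. Suppose $\eta\le\varepsilon$ on $\Delta$, or $\eta\ge1-\varepsilon$ on $\Delta$. We claim that, with $C$ absolute,
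$$\limsup_n\mathbb P(\text{a path meets }n\Delta)\le C\varepsilon.\tag{8.1}$$

Reveal the paths from their endpoints, dimer by dimer, and stop on reaching $n\Delta$. Let $\mathcal F$ be the information revealed. Choose a fixed complex test density $\varphi$ in $\{|\zeta|<\frac14\}$ with $\int\varphi k=\partial_\zeta k(0)$ for harmonic $k$. It has mean zero.

Let $U'\subset\mathbb D$ be simply connected and contain the interior of $\Delta$. Let $\Phi:(U',0)\to(\mathbb D,0)$ be its Riemann map. Then
$$G_U(\varphi,\bar\varphi)-G_{U'}(\varphi,\bar\varphi)=\frac{|\Phi'(0)|^2-1}{4\pi^2}.$$
This is nonnegative. By the Schwarz lemma and compactness, it is at least an absolute $c>0$ if $U'$ omits a point of $\Delta$.

Apply Proposition 15 before and after conditioning. The conditional variances are uniformly integrable, because fourth moments are bounded. Since $\mathbb E[L\mid\mathcal F]=0$, the law of total variance gives
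$$c\,\mathbb P(\text{a path meets }n\Delta)\le\operatorname{Var}\mathbb E[\langle\chi,\varphi\rangle\mid\mathcal F]+o(1)\le C\varepsilon+o(1).$$
This proves (8.1).

Now choose $k$ such discs on which $\eta\le k^{-2}$, and $k$ on which $\eta\ge1-k^{-2}$. Put a fixed smooth probability density in each disc. Let $\varphi_0$ and $\varphi_1$ be the averages over the two families. If the discs are far enough apart in the hyperbolic metric, then $G(\varphi_i,\varphi_i)\le C/k$.

By (8.1), with probability $1-O(1/k)-o(1)$ we have $\chi=0$ on the first family and $\chi=1$ on the second. On this event no loop surrounds points of both families. Hence
$$\mathbb E\big[\langle L,\varphi_0\rangle^2;\ \text{this event}\big]\le\mathbb E\langle L,\varphi_1-\varphi_0\rangle^2\le\operatorname{Var}\langle H'-H,\varphi_1-\varphi_0\rangle\le C/k+o(1).$$
So $\langle H'-H,\varphi_0\rangle$ is small in probability. Since $H$ and $H'$ are independent, $\langle H,\varphi_0\rangle$ is close in probability to a deterministic constant.

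For any $\varphi\in C_c^\infty(U)$, apply Proposition 15 to $\varphi-(\int\varphi)\varphi_0$ and let $k\to\infty$. We obtain
$$\langle H,\varphi\rangle-\operatorname{median}\langle H,\varphi\rangle\ \Longrightarrow\ \mathcal N(0,G(\varphi,\varphi)).\tag{8.2}$$

### 8.3. Moments

Let $\varphi$ be a smooth probability density, compactly supported in a Euclidean disc $\Delta\Subset U$. Put $Y=\langle H,\varphi\rangle$. Reveal the dimers at boundary vertices outside $n\Delta$, one at a time, until no vertex outside $n\Delta$ remains. Let $c_t$ be the lower conditional median of $Y$ after $t$ steps.

Two outcomes of one step change the boundary heights by at most 1. By monotonicity, $|c_{t+1}-c_t|\le1$. By (8.2), there is $R$ such that $\mathbb P(|Y-c_t|>R\mid\mathcal F_t)\le\frac1{10}$ for all typical remainders and all large $n$.

So, after any typical stopping time, the median moves by more than $2R$ at a later typical time with conditional probability at most $\frac19$. Iterating, $c_{\rm end}-c_0$ has geometric tails outside the atypical event. That event is negligible in all moments, because heights vary by $O(n)$.

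Let $\varphi'$ be a smooth probability density supported in $U\setminus\overline\Delta$. The variable $\langle H,\varphi'\rangle$ is known at the end. By Proposition 15, $Y-\langle H,\varphi'\rangle$ has bounded centered moments. So $Y-c_{\rm end}$ has bounded moments, and hence so does $Y-c_0$.

Together with Proposition 15, this shows that (8.2) holds in all moments, with the mean in place of the median.

### 8.4. Independence of the components

Let $U''\Subset U$ be a smooth Jordan domain containing the support of $\varphi$. Condition on all dimers that cover a vertex outside $nU''$. By what has been proved, $\langle H,\varphi\rangle$ minus its conditional mean has conditional law tending to $\mathcal N(0,G_{U''}(\varphi,\varphi))$.

The variance of the conditional mean tends to $G_U(\varphi,\varphi)-G_{U''}(\varphi,\varphi)$, which vanishes as $U''\uparrow U$. So the field in $U$ is asymptotically independent of the fields in all other components. Joint convergence within a component follows by taking linear combinations. The limits do not depend on the subsequences chosen, so Theorem B is proved. ∎
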